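\documentclass[a4paper,10pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theo}{Theorem}[section]
\newtheorem{lemm}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{coro}[theo]{Corollary}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\T}{\mathbb T}
\newcommand{\Prob}{\mathbb P}
\newcommand{\Hi}{\mathcal H}
\newcommand{\Op}{\mathrm{Op}}
\newcommand{\Av}{\mathop{\mathrm{Av}}\nolimits}
\newcommand{\one}{\mathbf 1}
\newcommand{\e}{\epsilon}

\begin{document}

\title{{\sc A volume law for the eigenstates of coupled nonlinear quantized Anosov maps}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that every eigenstate of two coupled, nonlinearly perturbed quantum cat maps has entanglement entropy at least $c\log N$, where $N$ is the dimension of each subsystem. This order is the largest possible, and the statement is false for every linear map of the same family. We deduce it from a bound of the same order for the mean entropy of an arbitrary evolved state. The proof combines a dispersion estimate for logarithmic times with a nonlinear uncertainty principle.
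\end{abstract}

\section{Introduction}

A basic prediction of quantum chaos is that the eigenstates of two interacting chaotic systems are highly entangled. If $\psi=\sum_j\sqrt{\lambda_j}\,a_j\otimes b_j$ is the Schmidt decomposition of a unit vector of $\C^N\otimes\C^N$, its entanglement entropy is
$$S(\psi)=-\sum_j\lambda_j\log\lambda_j\in[0,\log N].$$
For a random vector it is close to $\log N-1/2$ \cite{Pa}. Random matrix theory predicts the same value for typical eigenstates and long time evolved states of coupled chaotic quantum maps, and this is well supported numerically \cite{La,BL,BCR,TLSB}. In particular one expects a ``volume law'': $S$ should be proportional to $\log N$, that is, to the number of qubits in a subsystem.

Little of this has been proven for deterministic systems (see \cite{VR} for the parallel question in many-body theory). For unstable quadratic Hamiltonians on $\R^{2d}$, the entropy of a fixed initial state grows linearly in time \cite{BHY,DH}, but these results concern linear dynamics and give no information on eigenstates of quantum maps. The constraints on semiclassical measures obtained in \cite{An,AN} do not decide the question either, since even the Lebesgue measure is a product measure. We know of no lower bound on $S$, tending to infinity with $N$, for the eigenstates of a fixed nonlinear chaotic map.

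In this paper we establish the volume law for two coupled kicked particles on the circle, in the uniformly hyperbolic regime. The precise setting is given in Section \ref{s:maps}. It includes the coupled perturbed cat maps of \cite{BCR}, at the parameter values used there and at arbitrarily weak fixed coupling. If $U$ is the quantum map and the classical map is not linear, we show that for \emph{every} unit vector $\psi$
\begin{equation}\label{result}
\frac1T\sum_{t=0}^{T-1}S(U^t\psi)\geq c\log N,\qquad T\geq K\log N,
\end{equation}
where $c,K>0$ do not depend on $\psi$ or on the large integer $N$ (Theorem \ref{main}). Hence all eigenstates satisfy $S(\psi)\geq c\log N$ (Corollary \ref{eigen}). No randomness is involved, and there is no exceptional set of eigenstates. On the other hand, each linear map of the family has eigenstates with $S\leq\log4$ for infinitely many $N$ (Proposition \ref{linear}). Nonlinearity is therefore necessary and sufficient, and the Anosov property alone cannot imply (\ref{result}).

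The proof goes roughly as follows. Suppose that $S(U^t\psi)=o(\log N)$ for most $t$, and let $X_t$ and $Y_t$ be the sets of positions occupied by the two particles at time $t$. Because the interaction creates little entanglement, $\#X_t\,\#Y_t$ is at most about $N$. By the usual uncertainty principle, $\#Y_{t-1}\,\#Y_{t+1}$ is at least about $N$. It follows that
$$\#X_{t-1}\,\#X_{t+1}\leq N^{1+o(1)},$$
so the first particle saturates the uncertainty principle. For a linear map this does happen, with arithmetic progressions. For a nonlinear map it forces $X_{t-1}$ or $X_{t+1}$ to lie in a few short intervals. We show that the positions of both particles at time $t$ are then localized. Finally, propagation over a time $K\log N$ shows that no state stays localized in this way (Theorem \ref{spread}).

Our argument gives the order of magnitude of $S$, but not the random matrix value. The constant $c$ is obtained by contradiction from Bourgain's projection theorem \cite{Bo}, and it is not explicit.

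Two of the ingredients are close to earlier work. The dispersion estimate of Section \ref{s:long} is of the type introduced by Anantharaman \cite{An} and developed in \cite{AN,NZ,Sc}. We pass from it to expectation values by complex interpolation, as in the proof of the multivariate Golden--Thompson inequality in \cite{SBT}. The fact that a nonlinear phase improves the uncertainty principle under weak non-concentration assumptions is a recent theorem of Cohen and Dyatlov \cite{CD}. We need a variant on a lattice, in which the nonlinearity may degenerate slowly with $N$, and prove it in Appendix \ref{s:nup} by the same general method.

\section{Coupled kicked maps and their quantization}\label{s:maps}

We write $e(s)=e^{2\pi is}$ and $\T=\R/\Z$. The positions of the two particles are $q=(x,y)$. Let
$$W(q)=\tfrac12Bq\cdot q+V(q),$$
where $B$ is a symmetric $2\times2$ integer matrix and $V$ is real valued, real analytic and $\Z^2$ periodic. The classical map on $\T^4$ is $\Phi(q,p)=(\nabla W(q)+p,-q)$. It is linear exactly when $V$ is constant. Its orbits have the form $\Phi^t(q,p)=(q_t,-q_{t-1})$, with
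\begin{equation}\label{newton}
q_{t+1}+q_{t-1}=\nabla W(q_t)\pmod{\Z^2}.
\end{equation}
Throughout the paper we assume:
\begin{itemize}
\item[(H1)] at every point, both eigenvalues of the Hessian $\nabla^2W$ are larger than $2$;
\item[(H2)] $W_{xy}$ does not vanish identically on any horizontal or vertical line.
\end{itemize}
By the usual cone criterion, (H1) makes $\Phi$ an Anosov map. Assumption (H2) says that the particles interact. For example, let $B=\mathrm{diag}(n_1,n_2)$ and
$$4\pi^2V=k_1\cos2\pi x+k_2\cos2\pi y+k_c\cos2\pi(x+y).$$
Both assumptions hold if $k_c\neq0$ and $|k_i|+2|k_c|<n_i-2$ for $i=1,2$. The hyperbolic model of \cite{BCR} is, up to a change of variables for each particle, the case $n_i=4$, $k_i=1/4$, $k_c=1/2$.

From now on $N=(2\pi\hbar)^{-1}$ is an even integer. Let $\Z_N=N^{-1}\Z/\Z$, identified with a subset of $[0,1)$, and let $\Hi=\ell^2(\Z_N)\otimes\ell^2(\Z_N)$. Scalar products are linear in the second variable. The quantum map is
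$$U=(F\otimes F)D,\qquad F\phi(x')=N^{-1/2}\sum_{x\in\Z_N}e(-Nxx')\phi(x),$$
where $D$ is the multiplication by $e(NW)$. This function is well defined on $\Z_N^2$ because $N$ is even. Note that $S(U\psi)=S(D\psi)$.

To a unit vector $\psi\in\Hi$ we attach two probability measures. The first is the position distribution $\nu_\psi=|\psi|^2$ on $\Z_N^2\subset\T^2$. The second is the Husimi measure on $\T^4$,
$$d\mu_\psi=N^2|\langle\zeta_{z_1}\otimes\zeta_{z_2},\psi\rangle|^2dz_1dz_2 .$$
Here $z_1,z_2\in\T^2$ are the phase space points of the two particles, and the coherent states $\zeta_z$ satisfy $N\int|\zeta_z\rangle\langle\zeta_z|\,dz=1$ \cite{BoDB}. Superscripts $1$ and $2$ will denote the marginals of these measures on the first and second particle.

Let $\Op$ be the Weyl quantization on $\T^4$. If $f$ depends only on $q$, then $\Op(f)$ is the multiplication by $f$. We shall use the following standard estimates. There are $C$ and $k\geq1$ such that $\|\Op(f)\|\leq C\|f\|_{C^k}$ and
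\begin{equation}\label{calculus}
\begin{aligned}
\Big|\langle\psi,\Op(f)\psi\rangle-\int f\,d\mu_\psi\Big|&\leq CN^{-1}\|f\|_{C^k},\\
\|\Op(f)\Op(g)-\Op(fg)\|&\leq CN^{-1}\|f\|_{C^k}\|g\|_{C^k},\\
\|U^{-1}\Op(f)U-\Op(f\circ\Phi)\|&\leq CN^{-1}\|f\|_{C^k}.
\end{aligned}
\end{equation}
See \cite{BoDB} for the first one. The others are the composition formula and the Egorov theorem on the torus \cite[Section 2]{BDB}, which applies since $U$ is a quantized linear map multiplied by $e^{i\Op(V)/\hbar}$.

We fix $\eta=1/(4k)$ and write $\Omega^r$ for the $r$-neighborhood of a set $\Omega$. If $r\geq N^{-\eta}/2$, mollification gives a cutoff $0\leq\chi\leq1$, equal to $1$ on $\Omega$ and to $0$ outside $\Omega^r$, with $\|\chi\|_{C^k}=O(N^{1/4})$. Applying (\ref{calculus}) to such cutoffs gives, for fixed $t\in\Z$,
\begin{equation}\label{transport}
\mu_\psi(\Phi^{-t}\Omega)\leq\mu_{U^t\psi}(\Omega^r)+o(1),\qquad \mu_\psi(q\in E)\leq\nu_\psi(E^r)+o(1),
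\end{equation}
uniformly in $\psi$ and in the Borel sets $\Omega\subset\T^4$, $E\subset\T^2$.

\section{Long time propagation and thin sets}\label{s:long}

We say that a subset of $\T$ or $\T^2$ is \emph{$(u,\beta)$-thin} if it can be covered by at most $N^\beta$ closed balls of radius $N^{-u}$. The result of this section is that no state can follow a sequence of thin sets for a long logarithmic time. It uses only (H1).

\begin{theo}\label{spread}
There are $\gamma\in(0,1)$ and $c_0,K>0$ with the following property. Let $\mathcal U\subset(0,1/4]$ be finite, let $N$ be large enough depending on $\mathcal U$, and put $T=\lceil K\log N\rceil$. For $0\leq t<T$, let $E_t=\bigcup_{u\in\mathcal U}E_{t,u}\subset\T^2$, where $E_{t,u}$ is $(u,\gamma u)$-thin. Then, for all unit vectors $\psi$,
$$\frac1T\sum_{t<T}\nu_{U^t\psi}(\T^2\setminus E_t)\geq c_0.$$
\end{theo}

It will be essential that $\gamma$ and $c_0$ do not depend on the set of scales $\mathcal U$.

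Choose $1<\Lambda<L$ such that $\Lambda+1\leq\nabla^2W\leq L$. Let $n_L$ be the number of unit discs needed to cover a disc of radius $L$, and set
$$\gamma=\frac{\log\Lambda}{4\log L},\qquad K=\frac{16}{\log\Lambda},\qquad a=\log(2n_L).$$
Let $\tilde E_t$ be the union of the balls covering $E_t$, with their radii doubled. By mollification, there is a smooth function $0\leq\omega_t\leq a$ on $\T^2$, equal to $0$ on $E_t$ and to $a$ outside $\tilde E_t$, with $\nabla^l\omega_t=O(N^{l/4})$ for each $l$. We consider the damped propagator
$$U(z)=Ue^{-z\omega_{T-1}}\cdots Ue^{-z\omega_0},\qquad z\in\C.$$

\begin{lemm}\label{damped}
For large $N$, we have $\|U(z)\|\leq N^{-1}$ if $\mathrm{Re}\,z=1$ and $|\mathrm{Im}\,z|\leq\log N$.
\end{lemm}

\begin{proof}
We propagate plane waves on $\R^2$ by the WKB method and then count classical paths.

\emph{Lifting to the plane.} For a Schwartz function $\phi$ on $\R^2$, put
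$$\Pi\phi(q)=N^{-1}\sum_{n\in\Z^2}\phi(q+n)\quad(q\in\Z_N^2),\qquad\mathcal F\phi(q')=N\int e(-Nq\cdot q')\phi(q)\,dq.$$
Poisson summation gives $(F\otimes F)\Pi=\Pi\mathcal F$. Also, $\Pi$ commutes with multiplication by $e(NW)$ and by periodic functions, and
\begin{equation}\label{Pi}
\|\Pi\phi\|\leq\sup_q\sum_n|\phi(q+n)|.
\end{equation}
Fix $\vartheta\in C_0^\infty(\R^2)$ whose integer translates sum to $1$. For $p\in\Z_N^2$, let $\Theta_0(q)=p\cdot q$ and $\phi_0=e(N\Theta_0)\vartheta$. The $N^2$ vectors $\Pi\phi_0$ form an orthonormal basis of $\Hi$, so it suffices to show that $\|U(z)\Pi\phi_0\|=O(N^{-3})$. All estimates below are uniform in $p$ and $t$.

\emph{The phases.} Define inductively
$$G_t=\nabla(\Theta_t+W),\qquad g_t=G_t^{-1},\qquad\Theta_{t+1}(q')=(\Theta_t+W)(g_t(q'))-g_t(q')\cdot q'.$$
Then $\nabla\Theta_{t+1}=-g_t$, so $G_{t+1}=\nabla W-g_t$. By induction, the symmetric matrices $\nabla G_t$ satisfy $\Lambda\leq\nabla G_t\leq L$, and in particular $G_t$ is a diffeomorphism of $\R^2$. Differentiating the identity $G_{t+1}\circ g_{t+1}=\mathrm{id}$ a total of $l\geq2$ times gives
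$$\|\nabla^lg_{t+1}\|_\infty\leq\Lambda^{-l-1}\|\nabla^lg_t\|_\infty+C_l,$$
where $C_l$ depends only on $W$ and on bounds for the derivatives of orders $1,\dots,l-1$. Hence all derivatives of positive order of $g_t$ and $G_t$ are bounded uniformly in $t$.

\emph{The amplitudes.} Let $f$ be smooth and supported in a unit disc $Q$, and let $n\geq1$. The stationary phase theorem \cite[Theorem 7.7.5]{Ho}, together with integration by parts when $g_t(q')$ is at distance at least $1$ from $Q$, gives
\begin{equation}\label{phase}
\Big|\mathcal F\big(e(N(\Theta_t+W))f\big)-e(N\Theta_{t+1})\sum_{i<n}N^{-i}(P_{t,i}f)\circ g_t\Big|(q')\leq\frac{C_nN^{-n}\|f\|_{C^{2n+3}}}{(1+\mathrm{dist}(g_t(q'),Q))^3}.
\end{equation}
Here $P_{t,i}$ is a differential operator of order at most $2i$ whose coefficients are bounded with all their derivatives. The operator $P_{t,0}$ is the multiplication by a function of modulus $(\det\nabla G_t)^{-1/2}\leq\Lambda^{-1}$.

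Let $M$ be a large integer. For $0\leq j<M$, starting from $f_{0,0}=\vartheta$ and $f_{0,j}=0$ for $j\geq1$, define
$$f_{t+1,j}=\sum_{i\leq j}\big(P_{t,i}(e^{-z\omega_t}f_{t,j-i})\big)\circ g_t,\qquad\phi_t=e(N\Theta_t)\sum_{j<M}N^{-j}f_{t,j}.$$
We measure these amplitudes pointwise by
$$\mathcal N_t(q)=\sum_{j<M}\ \sum_{l\leq2(M-j)+3}N^{-3j/4-l/3}\,\|\nabla^lf_{t,j}(q)\|,$$
using the operator norm of multilinear forms. Expand $\nabla^lf_{t+1,j}(G_t(q))$ by the Leibniz and chain rules. Each term contains a derivative $\nabla^{l+2i-s}f_{t,j-i}(q)$, with $i,s\geq0$, and a derivative of $e^{-z\omega_t}$ of order at most $s$. Since $\|\nabla g_t\|\leq1$, the term with $i=s=0$ is bounded by $\Lambda^{-1}e^{-\omega_t(q)}\|\nabla^lf_{t,j}(q)\|$. Any other term contributes to $\mathcal N_{t+1}(G_t(q))$ at most
$$CN^{-3i/4+(2i-s)/3}(N^{1/4}\log N)^se^{-\omega_t(q)}\mathcal N_t(q)=CN^{-(i+s)/12}(\log N)^se^{-\omega_t(q)}\mathcal N_t(q).$$
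For large $N$ we therefore have
\begin{equation}\label{jets}
\mathcal N_{t+1}(G_t(q))\leq\Lambda^{-3/4}e^{-\omega_t(q)}\mathcal N_t(q).
\end{equation}

In particular $\mathcal N_t\leq C$, so the $C^{2(M-j)+3}$ norm of $e^{-z\omega_t}f_{t,j}$ is $O(N^{3M/4+1})$. The support of this function has diameter $O(L^t)$. We cut it into $O(L^{2t})$ pieces by a partition of unity and apply (\ref{phase}) with $n=M-j$ to each piece. With (\ref{Pi}), this yields
$$\|Ue^{-z\omega_t}\Pi\phi_t-\Pi\phi_{t+1}\|\leq CL^{2T}N^{1-M/4}.$$
We fix $M$ so that the right hand side is $O(N^{-4})$. As $\|Ue^{-z\omega_t}\|\leq1$, it remains to prove that $\|\Pi\phi_T\|=O(N^{-3})$.

\emph{Counting paths.} Fix $q$, and consider the paths $(q_t)_{0\leq t\leq T}$ in $\R^2$ with $q_{t+1}=G_t(q_t)$ and $q_T\in q+\Z^2$. Define
$$Z_t=\sup_Q\sum_{\text{paths with }q_t\in Q}\ \prod_{s=t}^{T-1}e^{-\omega_s(q_s)},$$
where $Q$ runs over unit discs. Clearly $Z_T\leq9$.

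Let $t<T$. The paths for which $q_t\notin\tilde E_t$ modulo $\Z^2$ contribute at most $n_Le^{-a}Z_{t+1}=Z_{t+1}/2$. For the others, $q_t$ lies, for some $u\in\mathcal U$, in one of $O(N^{\gamma u})$ discs of radius $2N^{-u}$. Let $n_u$ be the largest integer such that $2N^{-u}L^{n_u}\leq1$. During $n_u$ steps, the image of such a disc is contained in a unit disc. Hence
$$Z_t\leq\tfrac12Z_{t+1}+C\sum_{u\in\mathcal U}N^{\gamma u}Z_{\min(t+n_u,T)}.$$
By the choice of $\gamma$, we have $N^{\gamma u}\Lambda^{-n_u/2}=O(N^{-\gamma u})=o(1)$. We also have $N^{\gamma u}=o(N)$. A downward induction then gives $Z_t\leq9N\Lambda^{(T-t)/2}$ for large $N$. Since $|\phi_T|\leq\mathcal N_T$, we conclude from (\ref{Pi}) and (\ref{jets}) that
$$\|\Pi\phi_T\|\leq C\Lambda^{-3T/4}N\Lambda^{T/2}\leq CN^{-3}.\qedhere$$
\end{proof}

\begin{proof}[Proof of Theorem \ref{spread}]
The entire function $h(z)=e^{z^2}\langle U^T\psi,U(z)\psi\rangle$ is bounded on the strip $0\leq\mathrm{Re}\,z\leq1$, and $|h|\leq1$ on its left boundary. On the right boundary $|h|\leq e/N$. This follows from Lemma \ref{damped} if $|\mathrm{Im}\,z|\leq\log N$, and from the Gaussian factor otherwise. The three lines theorem gives $|h(s)|\leq(e/N)^s$ for $0\leq s\leq1$. Since $h(0)=1$, we may differentiate at $s=0$ and obtain
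$$\log N-1\leq-h'(0)=\sum_{t<T}\langle U^t\psi,\omega_tU^t\psi\rangle\leq a\sum_{t<T}\nu_{U^t\psi}(\T^2\setminus E_t).$$
The theorem follows with $c_0=1/(2aK)$.
\end{proof}

\section{Entanglement of time-evolved states}

\subsection{The case of linear maps}

We begin with the obstruction that the proof will have to overcome. It comes from Dirac combs, which also underlie the eigenfunctions of small Shannon entropy found by Olofsson \cite{Ol}.

\begin{prop}\label{linear}
Let $V$ be constant and $N=n^2$, with $n$ even. Then $U$ has a nonzero invariant subspace all of whose unit vectors satisfy $S\leq\log4$.
\end{prop}

\begin{proof}
Let $\mathcal L\subset\ell^2(\Z_N)$ consist of the functions of $j=Nx$ that are supported on $(n/2)\Z$ and have period $2n$. This space has dimension $4$. The Fourier transform exchanges the two conditions, so $F\mathcal L=\mathcal L$. At the point $Nq=(n/2)l$, $l\in\Z^2$, the function $e(NW)$ is a constant times $e(Bl\cdot l/8)$, which has period $4$ in each coordinate of $l$. Thus $\mathcal L\otimes\mathcal L$ is invariant under $U$. Its elements have at most four Schmidt coefficients.
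\end{proof}

\subsection{Weakly entangled states}

A sequence of unit vectors $\psi\in\Hi$, with $N\to\infty$, is called \emph{weakly entangled} if $S(\psi)=o(\log N)$. We can then choose $R=N^{o(1)}$ such that $S(\psi)/\log R\to0$. The Schmidt weights smaller than $1/R$ have sum at most $S(\psi)/\log R$. So the truncation
$$\psi'=\sum_{\lambda_j\geq1/R}\sqrt{\lambda_j}\,a_j\otimes b_j$$
has at most $R$ terms and satisfies $\|\psi-\psi'\|\to0$. A first consequence is that the two particles are nearly independent.

\begin{lemm}\label{independent}
Let $\psi$ be weakly entangled, and let $\varrho$ be either $\nu_\psi$ or $\mu_\psi$. If $(\varrho^1\otimes\varrho^2)(\Omega)=O(N^{-b})$ for some fixed $b>0$, then $\varrho(\Omega)\to0$.
\end{lemm}

\begin{proof}
We have $\nu_\psi^1=\sum\lambda_j|a_j|^2$ and $\nu_\psi^2=\sum\lambda_j|b_j|^2$. The Cauchy--Schwarz inequality gives $|\psi'(x,y)|^2\leq R\,\nu_\psi^1(x)\nu_\psi^2(y)$, whence
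$$\nu_\psi(\Omega)\leq2R\,(\nu_\psi^1\otimes\nu_\psi^2)(\Omega)+2\|\psi-\psi'\|^2.$$
The same proof applies to $\mu_\psi$, because the coherent state transform is an isometry on each factor.
\end{proof}

The second consequence is that a state which remains weakly entangled after one step occupies not much more than $N$ of the $N^2$ positions, at least where the interaction is not degenerate.

\begin{lemm}\label{size}
Let $\psi$ and $U\psi$ be weakly entangled, and write $\nu=\nu_\psi$. For every fixed $\e\in(0,1/4)$,
$$\nu\big\{(x,y):\ |W_{xy}(x,y)|\geq N^{-\e},\ \nu^1(x)\nu^2(y)\leq N^{-1-12\e}\big\}\to0.$$
\end{lemm}

\begin{proof}
Cut $[0,1)^2$ into $O(N^{4\e})$ squares of side at most $N^{-2\e}$, and keep those that meet $\{|W_{xy}|\geq N^{-\e}\}$. On such a square $I\times J$ we have $|W_{xy}|\geq N^{-\e}/2$ for large $N$. If $x\neq x'$ belong to $I$, the function $\varphi=W(x,\cdot)-W(x',\cdot)$ therefore satisfies on $J$
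$$\tfrac12N^{-\e}|x-x'|\leq|\varphi'|\leq\tfrac12,\qquad|\varphi''|\leq C|x-x'|.$$
Summation by parts gives
$$\Big|\sum_{y\in J\cap\Z_N}e(N\varphi(y))\Big|\leq\frac C{\min|\varphi'|}+\frac{C|J|\max|\varphi''|}{\min|\varphi'|^2}\leq\frac{CN^\e}{|x-x'|}.$$
These sums are the off-diagonal entries of $\mathcal M\mathcal M^*$, where $\mathcal M$ is the matrix $e(NW(x,y))$ restricted to the lattice points of $I\times J$. By the Schur test, $\|\mathcal M\|\leq N^{1/2+\e}$ for large $N$.

The points with $\nu^1(x)\leq N^{-2}$ have total mass at most $1/N$. The rest of the set in the statement lies in the disjoint union $\Omega$ of the $O(N^{4\e}\log N)$ rectangles
$$\{x\in I:\alpha/2<\nu^1(x)\leq\alpha\}\times\{y\in J:\nu^2(y)\leq\alpha'\},\qquad\alpha\alpha'=2N^{-1-12\e},$$
where $\alpha\in[N^{-2},1]$ is a power of $2$.

The vector $D\psi$ is weakly entangled and has the same position distribution as $\psi$. Let $\psi''$ be its truncation, with Schmidt vectors $a_l',b_l'$ and a common value of $R$. Then
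$$\nu(\Omega)=\langle D\psi,\one_\Omega D\psi\rangle=\langle\psi'',\one_\Omega D\psi'\rangle+o(1).$$
The contribution of one rectangle is a combination, with coefficients at most $1$, of at most $R^2$ sums
$$\sum_{x,y}(\overline{a_l'}a_j)(x)\,(\overline{b_l'}b_j)(y)\,e(NW(x,y)).$$
On the rectangle, $|a_j|^2\leq R\alpha$ and $|b_j|^2\leq R\alpha'$. Since $a_l'$ and $b_l'$ are unit vectors, each sum is at most $R(\alpha\alpha')^{1/2}\|\mathcal M\|=O(RN^{-5\e})$. Hence $\nu(\Omega)\leq N^{-\e+o(1)}+o(1)$.
\end{proof}

\subsection{Nonlinear maps and their eigenstates}

We can now state the main result.

\begin{theo}\label{main}
Assume {\rm(H1)} and {\rm(H2)}, and suppose that $V$ is not constant. There are $c,K>0$ and $N_0$ such that, for all even $N\geq N_0$, all unit vectors $\psi\in\Hi$ and all integers $T\geq K\log N$,
$$\frac1T\sum_{t=0}^{T-1}S(U^t\psi)\geq c\log N.$$
\end{theo}

We first draw the conclusion for eigenstates.

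\begin{coro}\label{eigen}
Under {\rm(H1)} and {\rm(H2)}, the following are equivalent.
\begin{itemize}
\item[i)] The map $\Phi$ is not linear.
\item[ii)] There is $c>0$ such that, for all large even $N$, every normalized eigenvector of $U$ satisfies $S(\psi)\geq c\log N$.
\item[iii)] The smallest entanglement entropy of a normalized eigenvector of $U$ tends to infinity with $N$.
\end{itemize}
\end{coro}

\begin{proof}
For an eigenvector, $S(U^t\psi)$ does not depend on $t$, so i) implies ii) by Theorem \ref{main}. Clearly ii) implies iii). Finally iii) implies i), because the subspace of Proposition \ref{linear} contains an eigenvector.
\end{proof}

In the proof of the theorem we may assume, by exchanging the particles, that $V_x\not\equiv0$. The set
$$Y_0=\{y\in\T:V(\cdot,y)\text{ is constant}\}$$
is then finite. Let $d(y)$ be the distance from $y$ to $Y_0$, with $d=1$ if $Y_0$ is empty. For $y\in\Z_N$, let $D_y$ be the multiplication by $e(NW(\cdot,y))$ on $\ell^2(\Z_N)$. We call a set $X\subset\Z_N$ \emph{$(\kappa,A)$-spread} if
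$$\#(X\cap I)\leq A|I|^\kappa\qquad\text{for all intervals $I$ with }1/N\leq|I|\leq1.$$
The nonlinearity enters only through the next statement, which is proven in Appendix \ref{s:nup}.

\begin{prop}\label{twostep}
Assume that $V_x\not\equiv0$. For each $\kappa\in(0,1]$ there is $\e_1\in(0,1)$ such that the following holds for large $N$. If $X$ is $(\kappa,A)$-spread, $X'$ is $(\kappa,A')$-spread, $AA'\leq N^{1+\e_1}$ and $d(y)\geq N^{-\e_1}$, then
$$\|\one_{X'}FD_yF\one_X\|\leq N^{-\e_1}.$$
\end{prop}

We also need to know that localization passes from one particle to the other. By (H2) and Lemma \ref{sublevel}, there are $C$ and $m\geq1$ with the following property. If $h$ is the restriction of $W_{xy}$ to a horizontal or vertical line, or any primitive of such a restriction, then for $0<s\leq1$
\begin{equation}\label{finitetype}
\{w\in[0,1]:|h(w)|\leq s\}\ \text{ is covered by $C$ intervals of length }Cs^{1/m}.
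\end{equation}
Given $\psi_0$, we write $\psi_t=U^t\psi_0$, and we regard the classical positions $q_t=(x_t,y_t)$ as random variables under $\Prob=\mu_{\psi_0}$. By the \emph{$u$-grid} we mean the partition of $\T$ into $\lceil N^u\rceil$ equal half-open intervals.

\begin{lemm}\label{transfer}
Assume that $\psi_t$ is weakly entangled for $|t|\leq2$. Fix $u\in(0,\eta]$ and $\beta>0$, and let $H\subset\T$ be $(u,\beta)$-thin.
\begin{itemize}
\item[i)] Let $t,t'\in\{-1,0,1\}$ with $|t-t'|=1$. There is a $(u/2m,3\beta)$-thin set $H'$ such that $\Prob(x_{t'}\in H,\ y_t\notin H')\to0$. The same holds with $x$ and $y$ exchanged.
\item[ii)] Let $w$ be one of the variables $x_{-1},y_0,x_1$. There is a set $E\subset\T^2$, whose $N^{-\eta}$-neighborhood is $(u/4m^2,28\beta)$-thin, such that $\Prob(w\in H,\ q_0\notin E)\to0$.
\end{itemize}
\end{lemm}

\begin{proof}
i) Put $t''=2t-t'$ and $s=\max(t,t'')$. Up to order and signs, the phase space coordinates at time $s$ are $(x_t,x_{t''})$ for the first particle and $(y_t,y_{t''})$ for the second. We use these as coordinates for the measure $\mu_{\psi_s}$. Call an interval of the $(u/2m)$-grid heavy if it has mass larger than $N^{-2\beta}$ for the $y_t$ marginal of $\mu_{\psi_s}$. Let $H'$ be the union of the heavy intervals and their neighbors. It is $(u/2m,3\beta)$-thin for large $N$.

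By (\ref{newton}), the event to be estimated is $\Phi^{-s}\Omega$, where
$$\Omega=\{W_x(x_t,y_t)-x_{t''}\in H,\ y_t\notin H'\}.$$
Let $r=N^{-u}$. On $\Omega^r$, the point $y_t$ is not in a heavy interval, and $W_x(x_t,y_t)-x_{t''}\in H^{Cr}$. Fix $(x_t,x_{t''})$. By (\ref{finitetype}), the last condition confines $y_t$ to $O(N^\beta)$ intervals of length $O(r^{1/m})$, hence to $O(N^\beta)$ intervals of the grid. It follows that $(\mu_{\psi_s}^1\otimes\mu_{\psi_s}^2)(\Omega^r)=O(N^{-\beta})$. We conclude by Lemma \ref{independent} and (\ref{transport}).

ii) Put $u'=u/4m^2$. We apply i) twice along the chain $x_{-1},y_0,x_1$, starting from $w$. Outside an event of probability $o(1)$, the condition $w\in H$ then forces each of these three variables into a fixed $(u',9\beta)$-thin set. Now $W_x(x_0,y_0)=x_{-1}+x_1$ modulo $1$, and $W_{xx}>2$. So $q_0$ lies in a union $E$ of $O(N^{27\beta})$ balls of radius $O(N^{-u'})$. This set has the required property for large $N$.
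\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Take $\gamma,c_0,K$ from Theorem \ref{spread}. By cutting a longer time interval into blocks, at the cost of a factor $2$ in $c$, we may assume that $T=\lceil K\log N\rceil$. If the theorem is false, there are $N\to\infty$ and unit vectors $\psi$ whose mean entropy is at most $\delta_N^2\log N$, with $0<\delta_N\to0$. Call a time $t\in[2,T-3]$ \emph{good} if $S(U^s\psi)\leq\delta_N\log N$ for $|s-t|\leq2$. By the Markov inequality, all but $o(T)$ times are good. The preceding lemmas apply along any sequence of good times, so their conclusions hold uniformly over good times.

We fix the remaining constants in the following order. Put
$$\kappa_0=\frac\gamma{112m^2},\qquad\kappa=\frac{\kappa_0\eta}2.$$
Take $\e_1$ from Proposition \ref{twostep} and put $\e=\e_1/30$. Finally, let $\mathcal U=\{\eta,\eta/2,\eta/4,\dots,u_*\}$, where $u_*\leq\kappa\e/2m$.

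\smallskip
\emph{Step 1: a lower bound.} Let $t$ be a good time. We move it to the origin, writing $\psi_s=U^{t+s}\psi$ and $\nu_s=\nu_{\psi_s}$. For $s=\pm1$ and $u\in\mathcal U$, let $H_{s,u}$ be the union of the intervals of the $u$-grid whose $\nu_s^1$ mass exceeds $N^{-\kappa_0u}$. Its $(N^{-\eta}/2)$-neighborhood is $(u,\kappa_0u)$-thin. Put $H_s=\bigcup_uH_{s,u}$.

We choose three cutoffs, with values in $[0,1]$ and $C^k$ norms $O(N^{1/4})$. For $s=\pm1$, the function $\chi_s(x)$ vanishes on $H_s$ and equals $1$ outside its $(N^{-\eta}/2)$-neighborhood. The function $\chi_0(y)$ vanishes where $d(y)\leq N^{-u_*}/2$, equals $1$ where $d(y)\geq N^{-u_*}$, and has total variation $O(1)$. Each of them differs from $1$ only on a union of boundedly many $(u,\kappa_0u)$-thin sets, with $u\in\mathcal U$.

Apply Lemma \ref{transfer} ii) to each of these thin sets, and then the second inequality of (\ref{transport}). Since $28\kappa_0u=\gamma u/4m^2$, we obtain a set $E_t$, which is a union of boundedly many $(u',\gamma u')$-thin sets with $u'\in\mathcal U/4m^2$, such that
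$$\int\chi_1(x_1)\chi_0(y_0)\chi_{-1}(x_{-1})\,d\Prob\geq\nu_0(\T^2\setminus E_t)-o(1).$$
The proof of that lemma uses only $O(N^{27\kappa_0u})$ balls for each set. Thus, for large $N$, the sets belonging to the same scale $u'$ form together a single $(u',\gamma u')$-thin set. We put $E_t=\emptyset$ at the other times and apply Theorem \ref{spread}. It gives a good time for which the right hand side is at least $c_0-o(1)$, and we keep this time from now on. By (\ref{calculus}), the integral differs by $o(1)$ from $\langle\psi_0,(U^{-1}\chi_1U)\chi_0(U\chi_{-1}U^{-1})\psi_0\rangle$. Therefore
\begin{equation}\label{lower}
|\langle\chi_1\psi_1,\,U\chi_0U\,\chi_{-1}\psi_{-1}\rangle|\geq c_0-o(1).
\end{equation}

\smallskip
\emph{Step 2: the supports at times $\pm1$.} For $s=\pm1$ and every interval $I$ of length $N^{-w}$, $0\leq w\leq1$, we have
\begin{equation}\label{frostman}
\nu_s^1(I\setminus H_s)\leq3N^{u_*}|I|^\kappa.
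\end{equation}
This is trivial if $w<u_*$. Otherwise, the largest $u\in\mathcal U$ with $u\leq w$ satisfies $u\geq\eta w/2$. The interval $I$ meets at most three intervals of the $u$-grid, so the left hand side is at most $3N^{-\kappa_0u}\leq3|I|^\kappa$.

By (\ref{finitetype}) and (\ref{frostman}), the set $\{x\notin H_s,\ |W_{xy}|<N^{-\e}\}$ has $\nu_s^1\otimes\nu_s^2$ measure $O(N^{-\kappa\e/2m})$. Its $\nu_s$ measure tends to $0$ by Lemma \ref{independent}. Lemma \ref{size} then shows that
$$\nu_s\{x\notin H_s,\ \nu_s^1(x)\nu_s^2(y)\leq N^{-1-12\e}\}\to0.$$
The points with $\nu_s^1(x)<N^{-2}$ are also negligible. Thus, up to an error $o(1)$ in norm, $\chi_s\psi_s$ is supported in the disjoint union of the rectangles $X_{s,A}\times Y_{s,A}$, where $A\in[1,2N^2]$ is a power of $2$ and
$$X_{s,A}=\Big\{x\notin H_s:\frac1A\leq\nu_s^1(x)<\frac2A\Big\},\qquad Y_{s,A}=\Big\{y:\nu_s^2(y)\geq\frac A2N^{-1-12\e}\Big\}.$$
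We have $\#Y_{s,A}\leq2N^{1+12\e}/A$. By (\ref{frostman}), the set $X_{s,A}$ is $(\kappa,AN^\e)$-spread for large $N$.

\smallskip
\emph{Step 3: an upper bound.} Take a rectangle $X\times Y$ at time $-1$ and a rectangle $X'\times Y'$ at time $1$, with parameters $A$ and $A'$. Since $D$ is unitary and diagonal, the norm of $\one_{X'\times Y'}U\chi_0U\one_{X\times Y}$ equals
$$\rho=\|\one_{X'\times Y'}(F\otimes F)D\chi_0(F\otimes F)\one_{X\times Y}\|.$$

Suppose first that $AA'\leq N^{1+28\e}$. We discard the contractions $\one_{Y'}F$ and $F\one_Y$ acting on the second factor. What remains is diagonal in $y$, and Proposition \ref{twostep} gives
$$\rho\leq\max_{y:\,\chi_0(y)\neq0}\|\one_{X'}FD_yF\one_X\|\leq N^{-\e_1}.$$

Suppose next that $AA'>N^{1+28\e}$, so that $\#Y\,\#Y'\leq4N^{1-4\e}$. This time we discard the operators acting on the first factor. For each $x$, we are left with the matrix
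$$N^{-1}\sum_{w\in\Z_N}\chi_0(w)\,e\big(N(W(x,w)-w(y+y'))\big),\qquad y\in Y,\ y'\in Y'.$$
In the integer variable $Nw$, the second derivative of the phase lies between $2/N$ and $L/N$. By van der Corput's second derivative test and partial summation, the entries are $O(N^{-1/2})$. The Hilbert--Schmidt bound gives $\rho=O(N^{-2\e})$.

There are only $O(\log^2N)$ pairs of rectangles. The left hand side of (\ref{lower}) therefore tends to $0$, which is a contradiction.
\end{proof}

\appendix

\section{Sublevel sets of analytic functions}

We record a standard fact in the form needed above.

\begin{lemm}\label{sublevel}
Let $G\not\equiv0$ be real analytic on $\R^2$. Let $\mathcal Y=\{y:G(\cdot,y)\equiv0\}$ and $d(y)=\min(1,\mathrm{dist}(y,\mathcal Y))$. For each compact interval $I$ there are $C,m\geq1$ such that, for all $y\in[0,1]\setminus\mathcal Y$ and $0<s\leq1$, the set
$$\{\xi\in I:|G(\xi,y)|\leq s\,d(y)^m\}$$
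is covered by $C$ intervals of length $Cs^{1/m}$. The same holds, with the same constants, for every primitive of $G(\cdot,y)$.
\end{lemm}

\begin{proof}
For each $y_0$ we can write $G=(y-y_0)^j\tilde G$, with $\tilde G$ analytic and $\tilde G(\cdot,y_0)\not\equiv0$. Here $j=0$ unless $y_0\in\mathcal Y$. At each point $(\xi_0,y_0)$, some derivative $\partial_\xi^i\tilde G$ is nonzero. By compactness, there are $m$ and $b>0$ such that $I\times[0,1]$ is covered by finitely many rectangles, on each of which $|\partial_\xi^iG|\geq b\,d(y)^m$ for one fixed $i<m$.

We may assume $s<b$, by enlarging $C$. It then suffices to consider a function $h$ with $|h^{(i)}|\geq b$ on an interval, where $1\leq i\leq m$. By Rolle's theorem it takes each value at most $i$ times, so $\{|h|\leq s\}$ has at most $i+1$ components. Taking an $i$-th finite difference on a component shows that its length is $O(s^{1/i})$.
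\end{proof}

\section{A nonlinear uncertainty principle on the lattice}\label{s:nup}

Let $|\mathcal A|_\delta$ be the number of balls of radius $\delta$ needed to cover a set $\mathcal A$. We use Bourgain's projection theorem in the form given by He \cite[Theorem 1]{He}.

\begin{theo}[\cite{Bo,He}]\label{bourgain}
For $0<\alpha<2$ and $\kappa>0$ there is $\e>0$ such that the following holds for small $\delta$. Let $\mathcal A\subset[0,1]^2$, and let $\varrho$ be a probability measure on the lines through the origin. Assume that $|\mathcal A|_\delta\geq\delta^{-\alpha+\e}$ and that, for all $r\in[\delta,1]$, all discs $Q$ of radius $r$ and all arcs of directions $\Delta$ of length $r$,
$$|\mathcal A\cap Q|_\delta\leq\delta^{-\e}r^\kappa|\mathcal A|_\delta,\qquad\varrho(\Delta)\leq\delta^{-\e}r^\kappa.$$
Then the orthogonal projection $\pi$ onto some line in the support of $\varrho$ satisfies $|\pi\mathcal A'|_\delta\geq\delta^{-\alpha/2-\e}$ for all $\mathcal A'\subset\mathcal A$ with $|\mathcal A'|_\delta\geq\delta^\e|\mathcal A|_\delta$.
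\end{theo}

We also use the double large sieve \cite[Lemma 2.4]{BI}. If $\mu$ and $\mu'$ are finitely supported complex measures on $[-P,P]$ and $[-P',P']$, then
\begin{equation}\label{sieve}
\Big|\iint e(sw)\,d\mu(s)d\mu'(w)\Big|^2\leq C(1+PP')\,|\mu|^{\otimes2}\Big\{|s-s'|\leq\frac1{P'}\Big\}\,|\mu'|^{\otimes2}\Big\{|w-w'|\leq\frac1P\Big\}.
\end{equation}

The next proposition is the variant of \cite[Theorem 1.1]{CD} mentioned in the introduction. The condition on $\partial_x\partial_y\log|\Psi_{xy}|$ is theirs. So is the general scheme, which passes through uniform sets, an $L^4$ bound and a projection theorem.

\begin{prop}\label{nup}
For $\kappa\in(0,1]$ and $C_0\geq1$ there is $\e_0\in(0,1)$ such that the following holds for large $N$. Let $\Psi$ be real valued and smooth on a rectangle $I_0\times J_0\subset[0,1]^2$, with
$$C_0^{-1}\leq|\Psi_{xy}|\leq C_0,\qquad|\nabla\Psi_{xy}|\leq C_0,\qquad\big|\partial_x\partial_y\log|\Psi_{xy}|\big|\geq N^{-\e_0}.$$
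Let $X\subset I_0$ be $(\kappa,A)$-spread and $Y\subset J_0$ be $(\kappa,A')$-spread, with $AA'\leq N^{1+\e_0}$. Then the matrix $N^{-1/2}e(N\Psi(x,y))$, $x\in X$, $y\in Y$, has norm at most $N^{-\e_0}$.
\end{prop}

\begin{proof}
Otherwise there is a sequence of counterexamples with $\e_0\to0$ and $N\to\infty$. Along this sequence we write $a\lessapprox b$ for $a\leq N^{o(1)}b$. The norm of the matrix is then $\gtrapprox1$.

\emph{Uniform sets.} Let $n=\lceil(\log_2N)^{1/2}\rceil$, and consider the tree of dyadic intervals of lengths $2^{-jn}$, $0\leq j\leq n$. Working from the finest generation to the coarsest, sort the intervals according to their number of occupied children, up to a factor $2$. This splits $X$ into at most $(n+1)^n\lessapprox1$ classes. Within a class, each occupied interval of generation $j$ has between $d_j$ and $2d_j$ occupied children, where $d_j\leq2^n$. We do the same for $Y$, and replace $X,Y$ by a pair of classes for which the norm is still $\gtrapprox1$.

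The piecewise linear function taking the value $\log_N(d_0\cdots d_{j-1})$ at $jn/\log_2N$ is nondecreasing and $1$-Lipschitz. Along a subsequence, it converges uniformly on $[0,1]$ to a function $f$ with $f(0)=0$. Let $\sigma$ be the uniform probability measure on $X$. Since $2^n\lessapprox1$, we have $\#X=N^{f(1)+o(1)}$ and
\begin{equation}\label{uniform}
\sigma(I)\lessapprox N^{-f(u)},\qquad|X\cap I|_{N^{-v}}\lessapprox N^{f(v)-f(u)},
\end{equation}
uniformly in $0\leq u\leq v\leq1$ and in intervals $I$ of length at most $N^{-u}$. We define $g$ and $\sigma'$ in the same way for $Y$.

The Hilbert--Schmidt bound gives $N\lessapprox\#X\#Y$. As $\#X\leq A$, $\#Y\leq A'$ and $AA'\lessapprox N$, we get $A\lessapprox\#X$ and $A'\lessapprox\#Y$. By (\ref{uniform}), some interval of length $N^{-u}$ contains $\gtrapprox N^{-f(u)}\#X$ points of $X$, and similarly for $Y$. Comparing with the spreading assumption, we find
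\begin{equation}\label{profiles}
f(1)+g(1)=1,\qquad f(u)\geq\kappa u,\qquad g(u)\geq\kappa u.
\end{equation}
The operator $\mathcal T:L^2(\sigma)\to L^2(\sigma')$ with kernel $e(N\Psi)$ has norm $\gtrapprox1$. A normalized top singular vector satisfies $a=\|\mathcal T\|^{-2}\mathcal T^*\mathcal Ta$, hence $|a|\leq\|\mathcal T\|^{-1}$. After rescaling it, we have $|a|\leq1$ and $\int|\mathcal Ta|^4d\sigma'\gtrapprox1$.

\emph{Linearization.} Fix a \emph{window}, by which we mean numbers $0<u<v<1$ such that $\tau=v-u<\min(u,1-v)$. Put
$$\beta=f(v)-f(u),\qquad\beta'=g(1-u)-g(1-v).$$
Cut $\R$ into intervals $I$ of length $N^{-u}$, keep those that meet $X$, and choose $x_I\in X\cap I$. Define similarly intervals $J$ of length $N^{v-1}$ and points $y_J\in Y\cap J$. Set
$$\sigma_I=N^{f(u)}\sigma|_I,\quad\Av_I=N^{-f(u)}\sum_I,\qquad\sigma_J'=N^{g(1-v)}\sigma'|_J,\quad\Av_J=N^{-g(1-v)}\sum_J.$$
These measures and averages all have total mass $\lessapprox1$. With $h_I(y)=\int a(x)e(N\Psi(x,y))d\sigma_I(x)$, we have $\mathcal Ta=\Av_Ih_I$. The Cauchy--Schwarz inequality gives
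\begin{equation}\label{fourth}
1\lessapprox\Av_{I_1}\Av_{I_2}\Av_J\int|h_{I_1}h_{I_2}|^2d\sigma_J'.
\end{equation}

Let $M_{IJ}=\Psi_{xy}(x_I,y_J)$ and $b=\min(u,1-v)-\tau>0$. For $x\in X\cap I$ and $y\in Y\cap J$,
$$\Psi(x,y)=\Psi(x,y_J)+\Psi(x_I,y)-\Psi(x_I,y_J)+M_{IJ}(x-x_I)(y-y_J)+O(N^{-1-b}).$$
Let $\mu$ be the image of $\sigma_{I_1}\otimes\sigma_{I_2}$ under
$$\pi_J(x_1,x_2)=M_{I_1J}(x_1-x_{I_1})+M_{I_2J}(x_2-x_{I_2}),$$
and let $\mathcal E=\mathcal E(I_1,I_2,J)=\mu^{\otimes2}\{|s-s'|\leq N^{-v}\}$. Up to an error $\lessapprox N^{-b}$, the function $|h_{I_1}h_{I_2}|(y)$ is the modulus of the Fourier transform, at $N(y-y_J)$, of a complex measure dominated by $\mu$. We apply (\ref{sieve}) with $P=2C_0N^{-u}$ and $P'=N^v$. The measure $\sigma_J'$ gives mass $\lessapprox N^{-\beta'}$ to intervals of length $N^{u-1}$, so by duality
$$\int|h_{I_1}h_{I_2}|^2d\sigma_J'\lessapprox N^{\tau-\beta'}\mathcal E+N^{-b}.$$
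Moreover $\mu$ gives mass $\lessapprox N^{-\beta}$ to intervals of length $N^{-v}$. Together with (\ref{fourth}), this shows that
\begin{equation}\label{energy}
\mathcal E\lessapprox N^{-\beta},\qquad\Av_{I_1}\Av_{I_2}\Av_J\,\mathcal E\gtrapprox N^{\beta'-\tau}.
\end{equation}

Hence $\beta+\beta'\leq\tau$ for every window. This means that the continuous function $f(w)-g(1-w)-w$ is nonincreasing on $[0,1]$. By (\ref{profiles}), its values at $0$ and $1$ agree, so it is constant. We deduce that $\beta+\beta'=\tau$ for every window, and that $f(1)-f(w)=1-w-g(1-w)<1-w$ for $w<1$.

\emph{Choice of the window.} Since $f$ is Lipschitz and $f(1)>0$, there is $u_1\in(0,1)$ with $f'(u_1)>0$. Let $u_2$ be the largest $w\geq u_1$ such that $f(w)-f(u_1)=w-u_1$. We have just seen that $u_2<1$. Take $u=u_1$ if $u_2=u_1$, and $u$ slightly smaller than $u_2$ otherwise. Take $v$ slightly larger than $u_2$. This gives a window with $\beta<\tau$, and $f$ has a positive right derivative at $u$. As $f$ is nondecreasing, there is $\kappa_1>0$ such that
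\begin{equation}\label{window}
f(u+s)-f(u)\geq\kappa_1s\quad(0\leq s\leq\tau),\qquad0<\beta<\tau.
\end{equation}

\emph{Projections.} For $s\leq u$, the pairs with $|x_{I_1}-x_{I_2}|\leq N^{-s}$ have weight $\lessapprox N^{-\kappa s}$ in the average (\ref{energy}), by (\ref{uniform}) and (\ref{profiles}). They can therefore be discarded if $s$ tends to $0$ slowly enough. So we find $I_1,I_2$ with $|x_{I_1}-x_{I_2}|\gtrapprox1$, and a family $\mathcal J$ of $\gtrapprox N^{g(1-v)}$ intervals $J$, for all of which $\mathcal E\gtrapprox N^{-\beta}$.

Let $\mathcal A=(X\cap I_1)\times(X\cap I_2)$ and $J\in\mathcal J$. Cut $\R$ into intervals $\Delta$ of length $N^{-v}$. We have $\sum\mu(\Delta)^2\gtrapprox N^{-\beta}$, $\sum\mu(\Delta)\lessapprox1$ and $\mu(\Delta)\lessapprox N^{-\beta}$. Hence there are $\lessapprox N^\beta$ such intervals that carry together a mass $\gtrapprox1$. Let $\mathcal A_J\subset\mathcal A$ be their preimage under $\pi_J$. A square of side $N^{-v}$ has $\sigma_{I_1}\otimes\sigma_{I_2}$ mass $\lessapprox N^{-2\beta}$, so
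$$N^{2\beta}\lessapprox|\mathcal A_J|_{N^{-v}}\leq|\mathcal A|_{N^{-v}}\lessapprox N^{2\beta},\qquad|\pi_J\mathcal A_J|_{N^{-v}}\lessapprox N^\beta.$$

Let $0\leq s\leq\tau$. By (\ref{uniform}) and (\ref{window}), a disc $Q$ of radius $N^{-u-s}$ satisfies $|\mathcal A\cap Q|_{N^{-v}}\lessapprox N^{2\beta-2\kappa_1s}$. The direction of $\pi_J$ is given by the slope $\theta(y_J)$, where
$$\theta(y)=\frac{\Psi_{xy}(x_{I_1},y)}{\Psi_{xy}(x_{I_2},y)}\in[C_0^{-2},C_0^2],\qquad|(\log\theta)'|=\Big|\int_{x_{I_2}}^{x_{I_1}}\partial_x\partial_y\log|\Psi_{xy}|\,dx\Big|\gtrapprox1.$$
Here we used that the integrand has constant sign. If the slopes $\theta(y_J)$ lie in an interval of length $N^{-s}$, the points $y_J$ thus lie in an interval of length $\lessapprox N^{-s}$. By (\ref{uniform}) for $Y$, these $J$ form a proportion $\lessapprox N^{-g(s)}\leq N^{-\kappa s}$ of $\mathcal J$.

After a translation and a dilation by $N^u$, this contradicts Theorem \ref{bourgain}, applied with $\delta=N^{-\tau}$, $\alpha=2\beta/\tau$, the exponent $\min(\kappa,\kappa_1)$ and the image of the uniform measure on $\mathcal J$.
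\end{proof}

\begin{proof}[Proof of Proposition \ref{twostep}]
The entries of $FD_yF$ are $\mathcal K(x+x')$, where
$$\mathcal K(\xi)=N^{-1}\sum_{w\in\Z_N}e\big(N(W(w,y)-w\xi)\big)=\sum_{j\in\Z}\int\vartheta(w)\,e\big(N(W(w,y)-w(\xi+j))\big)dw.$$
Here $\vartheta\in C_0^\infty(\R)$ has integer translates that sum to $1$, and we used Poisson summation. As $2<W_{xx}\leq L$, the equation $W_x(w,y)=\xi$ has a unique solution $w(\xi,y)$, which is analytic on $\R^2$. Let $\varphi_y(\xi)$ be the critical value of $W(w,y)-w\xi$. Then
$$\varphi_y''(\xi)=-1/W_{xx}(w(\xi,y),y).$$
Stationary phase, and integration by parts for large $|j|$, give uniformly in $\xi\in[0,2]$ and $y\in[0,1]$
$$\mathcal K(\xi)=N^{-1/2}\sum_{|j|\leq C}a_y(\xi+j)\,e(N\varphi_y(\xi+j))+O(N^{-3/2}),$$
with $a_y$ in a bounded subset of $C_0^\infty(\R)$. The remainder contributes $O(N^{-1/2})$ to the operator norm. Writing $a_y$ as a Fourier integral separates the variables $x$ and $x'$ in the amplitude. So it suffices to bound the matrix $N^{-1/2}e(N\Psi)$ on $X\times X'$, where $\Psi(x,x')=\varphi_y(x+x'+j)$.

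This phase satisfies the first two assumptions of Proposition \ref{nup}, with $C_0$ independent of $y$. Let $\e_0$ be the corresponding exponent. We have $\partial_x\partial_{x'}\log|\Psi_{xx'}|=G(x+x'+j,y)$, where
$$G(\xi,y)=\partial_\xi^2\log|\varphi_y''(\xi)|.$$
Since $\log|\varphi_y''|$ is bounded on $\R$, the function $G(\cdot,y)$ vanishes identically exactly when $W_{xx}(\cdot,y)$ is constant. By the periodicity of $V$, this means that $y\in Y_0$.

Let $m'$ be the exponent given by Lemma \ref{sublevel} for $G$, and put
$$\ell=N^{-\e_0/2m'},\qquad\e_1=\kappa\e_0/8m'.$$
If $d(y)\geq N^{-\e_1}$, then $d(y)^{m'}\geq N^{-\e_0/2}$. The relevant values of $\xi$ at which $|G(\xi,y)|<N^{-\e_0}$ are then covered by $O(1)$ intervals of length $O(\ell)$.

Cut $[0,1]^2$ along a grid of mesh $\ell$. Call a cell bad if $|G(x+x'+j,y)|<N^{-\e_0}$ somewhere on it. Each row and each column contains $O(1)$ bad cells. By the spreading assumption, the block of our matrix in any cell has Hilbert--Schmidt norm at most $(AA'/N)^{1/2}\ell^\kappa\leq N^{-3\e_1}$. So the bad cells contribute $O(N^{-3\e_1})$ to the operator norm. Proposition \ref{nup} applies to each of the other cells, and together they contribute $O(\ell^{-1}N^{-\e_0})=O(N^{-\e_0/2})$. All contributions are $o(N^{-\e_1})$, which completes the proof.
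\end{proof}

\end{document}
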